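# Localisation of eigenfunctions on the two-dimensional uniform spanning tree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Laplacian of the two-dimensional uniform spanning tree almost surely has pure point spectrum, with eigenfunctions that decay exponentially in the intrinsic metric. No random potential is added: the only disorder is the shape of the tree. We show that at small energies $\lambda$ the Euclidean localisation length is of order $\lambda^{-4/13}$, and deduce that the generator of Brownian motion on the scaling limit of the tree also has pure point spectrum. This establishes, for this model, the localisation of 'fractons' predicted in the physics literature. The first result is also proved for uniform spanning forests in all higher dimensions.

## 1 Introduction

Let $\mathcal U$ be the uniform spanning tree (UST) of $\mathbb Z^2$, constructed by Pemantle [Pem]. Thanks to Wilson's algorithm [Wil], it is one of the few low-dimensional critical models on which anomalous diffusion can be analysed precisely. Barlow and Masson [BM] showed that its spectral dimension is $16/13$. The tree and its random walk have scaling limits [BCK1, HS], and Barlow, Croydon and Kumagai [BCK2] obtained detailed quenched and averaged estimates for the heat kernel.

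The spectral dimension is only one half of the picture of vibrations of a random fractal initiated by Alexander and Orbach [AO]. The other half, developed in [RT, LS, AH] and surveyed in [NYO], concerns the vibrational modes themselves, which are called fractons. These should all be localised, and a mode of small energy $\lambda$ should occupy a region of the size that the random walk explores in time $1/\lambda$. Heat kernel bounds do not distinguish point spectrum from continuous spectrum, and so leave this prediction open. Our purpose is to prove it for $\mathcal U$.

We first fix notation. Write $\mathbf P$ for the law of $\mathcal U$ and $\mathbf E$ for its expectation. Let $\gamma(x,y)$ be the path in $\mathcal U$ from $x$ to $y$, let $d_{\mathcal U}(x,y)$ be its length, and let $B_{\mathcal U}(x,r)$ denote intrinsic balls. The $\ell_\infty$ metric and its balls are $d_\infty$ and $B_\infty(x,r)$, and $\mu_x$ is the degree of $x$ in $\mathcal U$. The growth exponent of loop-erased random walk, the fractal dimension and the walk dimension are
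$$\kappa=\tfrac54,\qquad d_f=\tfrac2\kappa=\tfrac85,\qquad d_w=1+d_f=\tfrac{13}5 .$$
Thus $d_f/d_w=8/13$ and $1/(\kappa d_w)=4/13$. The Laplacian is
$$\mathcal L\psi(x)=\mu_x^{-1}\sum_{y:\,\{x,y\}\in\mathcal U}(\psi(x)-\psi(y)).$$
It is self-adjoint on $\ell^2(\mu)$, with spectrum in $[0,2]$. Define signed measures $\nu_{x,y}$ by requiring $\int f\,d\nu_{x,y}$ to be the kernel of $f(\mathcal L)$ with respect to $\mu$. The heat kernel of simple random walk on $\mathcal U$ is then $p_n(x,y)=\int(1-\lambda)^n\nu_{x,y}(d\lambda)$, and we set $\tilde p_n=(p_n+p_{n+1})/2$.

For an open interval $I$, the *eigenfunction correlator* is the total variation
$$Q(x,y;I)=|\nu_{x,y}|(I).$$
It bounds the kernels of $e^{it\mathcal L}\mathbf 1_I(\mathcal L)$ and $\cos(t\sqrt{\mathcal L})\mathbf 1_I(\mathcal L)$ uniformly in $t$. Its decay is therefore a strong form of dynamical localisation; see [AW].

**Theorem 1.1.** *There is a deterministic finite set $\mathcal Z$ with the following property. For each open interval $I$ with closure in $(0,2)\setminus\mathcal Z$, there exists $c>0$ such that*
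$$\mathbf E\sum_x e^{c\,d_{\mathcal U}(0,x)}Q(0,x;I)<\infty.\tag{1.1}$$
*Moreover, $\mathbf P$-a.s., the whole space $\ell^2(\mu)$ has an orthonormal basis $(\psi_j)$ of eigenfunctions of $\mathcal L$, each satisfying $|\psi_j(x)|\le C_je^{-c_jd_{\mathcal U}(0,x)}$ for some $C_j,c_j\in(0,\infty)$.*

In the Euclidean metric this decay is faster than exponential, which is the 'superlocalisation' of Lévy and Souillard [LS]. Aharony and Harris [AH] stressed that typical and averaged decay should differ, and the next result confirms this. A similar difference was found for the heat kernel in [BCK2].

**Corollary 1.2.** *Let $I$ be as in Theorem 1.1. There exist $c,C\in(0,\infty)$ such that the following hold.*

*(a) $\mathbf P$-a.s., $Q(0,x;I)\le\exp(-c|x|^{5/4}(\log|x|)^{-1/4})$ for large $|x|$. Each $\psi_j$ satisfies a bound of the same form.*

*(b) If $x=(n,0)$ and $n$ is large, then $e^{-Cn}\le\mathbf EQ(0,x;I)\le e^{-cn}$.*

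We turn to the bottom of the spectrum, where the fractal geometry of $\mathcal U$ determines the size of the eigenfunctions.

**Theorem 1.3.** *There exist $\beta>1$ and $\lambda_0,c,C\in(0,\infty)$ such that, for $\lambda\in(0,\lambda_0)$ and $I_\lambda=(\lambda/\beta,\beta\lambda)$,*
$$\mathbf EQ(0,x;I_\lambda)\le C\lambda^{8/13}\exp\big(-c\lambda^{4/13}|x|\big)\qquad\text{for all }x\in\mathbb Z^2,$$
$$\mathbf EQ(0,x;I_\lambda)\ge c\lambda^{8/13}\qquad\text{for }|x|\le\lambda^{-4/13}.$$

Summing these bounds over $x$ identifies the localisation length up to constants.

**Corollary 1.4.** *For each $p>0$ and $\lambda\in(0,\lambda_0)$,*
$$\left(\frac{\sum_x|x|^p\,\mathbf EQ(0,x;I_\lambda)}{\sum_x\mathbf EQ(0,x;I_\lambda)}\right)^{1/p}\asymp\lambda^{-4/13}.$$

Since Theorem 1.3 has no logarithmic errors, it survives in the scaling limit. Let $(\mathcal T,d_{\mathcal T},\mu_{\mathcal T},\phi_{\mathcal T},\rho)$ be the limit of $\mathcal U$ constructed in [BCK1, HS]. This is a measured real tree with root $\rho$ and a continuous map $\phi_{\mathcal T}$ into $\mathbb R^2$. Let $-\mathcal L_{\mathcal T}$ be the generator of its Brownian motion.

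**Theorem 1.5.** *There exists $c>0$ such that, $\mathbf P$-a.s., $L^2(\mu_{\mathcal T})$ has an orthonormal basis $(\psi_j)$ with $\mathcal L_{\mathcal T}\psi_j=\lambda_j\psi_j$ and*
$$\int_{\mathcal T}\exp\big(c\lambda_j^{4/13}|\phi_{\mathcal T}(x)|\big)\psi_j(x)^2\,\mu_{\mathcal T}(dx)<\infty .$$

Planarity is not needed for localisation itself.

**Theorem 1.6.** *Theorem 1.1 holds for the uniform spanning forest of $\mathbb Z^d$, for every $d\ge3$. Here the sum in (1.1) is over the component of $0$, and each $\psi_j$ is supported on one component and decays exponentially in its intrinsic metric.*

The closest rigorous results concern other sources of localisation. On symmetric deterministic fractals, pure point spectrum arises from compactly supported eigenfunctions [BK, Tep, Sab]. With an independent random potential added, localisation is known on certain trees of finite dimension [Bre], and near the spectral edge on the Sierpiński gasket graph [SWZ]. Random radial trees, which reduce to one dimension by symmetry, are treated in [DFS]. In one dimension, discrete disorder was handled in [CKM], and independent, bounded, non-stationary disorder by Gorodetski and Kleptsyn [GK].

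Along a path of $\mathcal U$, the side branches act as a potential, but this potential is discrete, dependent and unbounded, and has poles in the energy. We overcome this in two steps. The first is a localisation estimate which needs independent randomness only in some short pieces of a path, and assumes nothing about the tree between them. It uses the Furstenberg-type non-degeneracy condition of [GK], but is proved by comparing a forward and a backward martingale. The second step produces such pieces at every scale, using local moves that preserve the law of $\mathcal U$.

**Remark 1.7.** We do not prove (1.1) for intervals that meet $\mathcal Z$. Nor do we prove a lower bound matching Corollary 1.2(a), or one matching Theorem 1.3 when $|x|\gg\lambda^{-4/13}$.

Section 2 contains the localisation estimate, and Section 3 a mixing property of the UST. In Section 4 we construct the local moves, and in Section 5 we prove Theorems 1.1 and 1.3 and Corollary 1.2. Sections 6 and 7 treat the scaling limit and higher dimensions. Constants $c,C$ may change from line to line, and integer parts are omitted where they play no role.

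## 2 Switches and a two-point estimate

In this section $G$ is a deterministic forest of bounded degree without isolated vertices. We write $d$ for its graph distance, define $\mu$ and $\mathcal L$ as above, and write $\langle\cdot,\cdot\rangle_X$ for the inner product of $\ell^2(X,\mu)$.

A *bush* is a finite connected set $S$ that is joined to its complement by exactly one edge $\{z,w\}$, where $w\in S$. We call $z$ its *base*, and $\max_{v\in S}d(z,v)$ its *depth*. Suppose $\lambda$ is not a Dirichlet eigenvalue of $S$. Then every solution of $\mathcal L\psi=\lambda\psi$ on $S$ satisfies
$$\psi(w)-\psi(z)=V_S(\lambda)\psi(z),$$
where $V_S$ is a rational function.

To expand $V_S$, let $g$ be the Green operator of $S$. Its kernel with respect to $\mu$ at $(u,v)$ is the distance from $z$ to the branch point of $z,u,v$. We have $\psi=\psi(z)+\lambda g\psi$ on $S$, and summing the equation over $S$ gives $\psi(w)-\psi(z)=\lambda\langle1,\psi\rangle_S$. Hence, for small $\lambda$,
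$$V_S(\lambda)=\sum_{k\ge0}\lambda^{k+1}\langle1,g^k1\rangle_S=(2|S|-1)\lambda+W(S)\lambda^2+\cdots,\qquad W(S)=\sum_{v\in S}(2n_v-1)^2.\tag{2.1}$$
Here $n_v$ is the number of vertices of $S$ whose path to $z$ contains $v$.

A *piece* is given by a path $(z^-,z,\dots,z',z^+)$, with $z\ne z'$, such that all side branches at $z,\dots,z'$ are bushes. Its vertices are $z,\dots,z'$ and those of these bushes, and its *length* is $d(z,z')$. A path *crosses* the piece if it contains $(z^-,\dots,z^+)$.

Fix a scale $R\ge1$. For a solution of $\mathcal L\psi=\lambda\psi$ on the piece, set
$$u=\begin{pmatrix}\psi(z)\\R(\psi(z)-\psi(z^-))\end{pmatrix},\qquad u'=\begin{pmatrix}\psi(z')\\R(\psi(z^+)-\psi(z'))\end{pmatrix},\qquad H(h)=\begin{pmatrix}1&0\\h&1\end{pmatrix}.$$
Then $u'=A(\lambda)u$. The matrix $A(\lambda)\in SL_2(\mathbb R)$ is the ordered product of the factors
$$H\Big(-R\lambda\mu_v-R\sum_{S}V_S(\lambda)\Big)\qquad\text{and}\qquad\begin{pmatrix}1&1/R\\0&1\end{pmatrix},\tag{2.2}$$
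one for each vertex $v$ and one for each edge of the path from $z$ to $z'$. The sum is over the side branches at $v$.

**Definition 2.1.** A *switch* is a piece with three states. State 1 is the piece itself. In state 2, the edges inside one side branch at $z$ are replaced by another tree on the same vertices. In state 3 this is done at $z'$ instead. The three transfer matrices have the form
$$A_1=A,\qquad A_2=AH(h),\qquad A_3=H(h')A.$$
For $b\in(0,1)$ and an interval $I$, we call this a *$b$-switch on $I$* if none of the bushes involved has a Dirichlet eigenvalue in $I$ and, throughout $I$:

- $\|A\|$, $|h|$ and $|h'|$ are at most $1/b$;
- $|A_{12}|$, $|h|$ and $|h'|$ are at least $b$, where $A_{12}$ is the upper right entry of $A$;
- the $\lambda$-derivatives of $A$, $h$ and $h'$ are bounded by $1/(b|I|)$.

Matrices act on the projective line $\mathbb P^1$, which we equip with the metric $|\det(u,\tilde u)|/(|u||\tilde u|)$.

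**Lemma 2.2.** *There exists $\varepsilon=\varepsilon(b)>0$ with the following property. For any $(A,h,h')$ satisfying the first two bounds above, there are $1$-Lipschitz functions $F_1,F_2,F_3:\mathbb P^1\to[-1,1]$ such that*
$$\sum_{s=1}^3F_s(\theta)=0,\qquad\frac13\sum_{s=1}^3F_s(A_s\theta)\ge\varepsilon\qquad\text{for all }\theta\in\mathbb P^1.$$

*Proof.* The functions $\sum_sF_s\circ A_s$, with $F_s$ continuous and $\sum_sF_s=0$, form a linear space. Suppose it contains no strictly positive function. By the Hahn–Banach theorem it is then annihilated by a probability measure $m$, and so the images of $m$ under $A_1,A_2,A_3$ coincide.

Thus $m$ is invariant under $H(h)$, and its image under $A$ is invariant under $H(h')$. The only probability measure invariant under either of these matrices is the point mass at the direction of $(0,1)$. So $A$ fixes that direction, which contradicts $A_{12}\ne0$.

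Hence suitable continuous $F_s$ exist for some $\varepsilon>0$. By approximation and scaling we can make them $1$-Lipschitz and bounded by one. The same functions work for nearby $(A,h,h')$, so compactness gives a uniform $\varepsilon$. $\square$

Now suppose a path crosses $n$ disjoint $b$-switches on $I$, numbered in order, and give them independent uniform states $\omega_1,\dots,\omega_n$. Let $X_k$ be the component of $z_k^-$ after deleting the edge $\{z_k^-,z_k\}$. Let $Y_k$ be the component of $z_k^+$ after deleting $\{z_k',z_k^+\}$. The graph on $X_k$ depends only on $(\omega_i)_{i<k}$, and that on $Y_k$ only on $(\omega_i)_{i>k}$.

Let $D$ be a finite set containing the $n$ pieces. Write $\Pi_\lambda$ for the orthogonal projection onto the functions that vanish off $D$ and solve $\mathcal L\psi=\lambda\psi$ on $D$.

**Proposition 2.3.** *There exist $c,C\in(0,\infty)$, depending only on $b$, such that the following holds. For fixed unit vectors $\varphi,\varphi'$ supported in $X_1$ and $Y_n$ respectively, and for $\delta\in(0,1]$,*
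$$\mathbf P\big(|\langle\varphi,\Pi_\lambda\varphi'\rangle|\ge\delta\text{ for some }\lambda\in I\big)\le C\delta^{-4}e^{-cn}.$$

*Proof.* For each $\omega$ in the event, choose such a $\lambda$ and set $\psi=\Pi_\lambda\varphi/\|\Pi_\lambda\varphi\|$. Then $\langle\psi,\varphi\rangle\ge\delta$ and $|\langle\psi,\varphi'\rangle|\ge\delta$. Let $u_k,u_k'$ be the vectors of $\psi$ at the $k$th switch.

None of these vectors is zero. Indeed, if $u_k=0$, then $\psi\mathbf 1_{X_k^c}$ lies in the range of $\Pi_\lambda$. It is orthogonal to $\varphi$, hence to $\psi$, and so it vanishes. This contradicts $\langle\psi,\varphi'\rangle\ne0$.

Write $\theta_k,\theta_k'$ for the directions of $u_k,u'_k$. Let $\eta$ be the least of their $2n$ norms, and let $j$ be an index at which it is attained. Note that $|u_j|,|u_j'|\le C\eta$.

We mark with a tilde the objects belonging to a second configuration $\tilde\omega$ in the event. If $\omega_i=\tilde\omega_i$ for all $i<k$, then Green's identity on $X_k$ gives
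$$|\det(u_k,\tilde u_k)|=R|\lambda-\tilde\lambda|\,|\langle\psi,\tilde\psi\rangle_{X_k}|\le R|\lambda-\tilde\lambda|.\tag{2.3}$$
If instead $\omega_i=\tilde\omega_i$ for all $i>k$, the same holds with $u_k'$ and $Y_k$.

*Step 1: dividing the event into clusters.* Let $\zeta>0$ be a small constant depending on $b$. We treat the configurations with $j\le(n+1)/2$. The others are handled by reversing the path and, if necessary, changing the sign of $\psi$.

Fix $j$ and condition on $\omega_1,\dots,\omega_j$. Cut $\mathbb P^1$ into arcs of diameter at most $\zeta\delta^2$, and $I$ into intervals of length at most $\zeta|I|$. Sort the configurations according to the arc containing $\theta_j$ and the interval containing $\lambda$. This gives at most $C\zeta^{-2}\delta^{-2}$ classes.

Go through one class in order of increasing $\eta$. If $\langle\psi,\psi^\circ\rangle_{X_j}>\delta^2/2$ for some earlier *leader* $\psi^\circ$, assign the configuration to one such leader. Otherwise make it a new leader. If there are $N$ leaders, then testing their sum against $\varphi$ gives
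$$N^2\delta^2\le\Big\|\sum\psi^\circ\Big\|_{X_j}^2\le N+\tfrac12N^2\delta^2 .$$
Hence $N\le2\delta^{-2}$. A *cluster* consists of a leader and the configurations assigned to it.

By the equality in (2.3) with $k=j$, each member of a cluster satisfies $R|\lambda-\lambda^\circ|\le C\zeta\eta\eta^\circ$, where $\lambda^\circ,\eta^\circ$ belong to the leader. The leader has the smallest $\eta$ in its cluster, so any two members satisfy
$$R|\lambda-\tilde\lambda|\le C\zeta\eta^\circ(\eta+\tilde\eta)\le2C\zeta\eta\tilde\eta.\tag{2.4}$$

*Step 2: each cluster is exponentially unlikely.* Fix a cluster. By (2.3) and (2.4), two members that agree before $k$ have directions $\theta_k$ within $C\zeta$ of each other. So there is a deterministic function $\sigma_k$ of $(\omega_i)_{i<k}$ that is within $C\zeta$ of $\theta_k$ on the cluster. Similarly, there is a function $\sigma_k'$ of $(\omega_i)_{i>k}$ that is within $C\zeta$ of $\theta_k'$ on the cluster. We extend both arbitrarily to all values of their arguments.

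Let $F_{k,s}$ be given by Lemma 2.2 for the $k$th switch at energy $\lambda^\circ$. For every $\omega$, define
$$\Sigma=\sum_{k>j}F_{k,\omega_k}\big(A_{k,\omega_k}(\lambda^\circ)\sigma_k\big),\qquad\Sigma'=\sum_{k>j}F_{k,\omega_k}(\sigma_k').$$
Each term of $\Sigma$ has conditional mean at least $\varepsilon$ given the earlier states. Each term of $\Sigma'$ has conditional mean zero given the later states.

On the cluster, however, $\theta_k'=A_{k,\omega_k}(\lambda)\theta_k$ and $|\lambda-\lambda^\circ|\le\zeta|I|$. Thus $|\Sigma-\Sigma'|\le C\zeta(n-j)$ there. Choose $\zeta$ so that $C\zeta\le\varepsilon/3$. Then, on the cluster, either $\Sigma\le2\varepsilon(n-j)/3$ or $\Sigma'\ge\varepsilon(n-j)/3$. By the Azuma–Hoeffding inequality, the cluster has conditional probability at most $2e^{-\varepsilon^2(n-j)/18}$. Summing over clusters, classes and $j$ completes the proof. $\square$

## 3 Spatial mixing of the UST

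The next lemma allows us to treat distant boxes as independent, at a cost of one constant per box. A different decorrelation result for the UST is given in [LR]. Write $B_n=B_\infty(0,n)$, and say an edge is *in* a set if both its endpoints are.

**Lemma 3.1.** *There exists $C<\infty$ such that the following holds for $n\ge10$. If $\mathcal A$ depends only on edges in $B_n$, and $\mathcal A'$ depends only on finitely many edges not in $B_{4n}$, then $\mathbf P(\mathcal A\cap\mathcal A')\le C\,\mathbf P(\mathcal A)\mathbf P(\mathcal A')$.*

*Proof.* It suffices to consider the UST of a large finite box. Given the edges not in $B_{4n}$, the remaining ones form the UST of $B_{4n}$ with its boundary vertices identified according to some partition $\xi$. Call this law $\mathbf P_\xi$, and let $\xi=0$ denote no identifications. We show that the restrictions of $\mathbf P_\xi$ and $\mathbf P_0$ to $B_n$ are comparable up to an absolute constant, which implies the lemma.

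Let $\partial=B_n\setminus B_{n-1}$. Remove from the identified graph the vertices of $B_{n-1}$ and the edges in $B_n$, and call the result $G_\xi$. Write $\mathcal E(u)=\sum(u(x)-u(y))^2$, where the sum is over its edges. For $f:\partial\to\mathbb R$, let $\mathcal E_\xi(f)$ be the least energy of an extension of $f$ to $G_\xi$. Clearly $\mathcal E_\xi\ge\mathcal E_0$.

A possible configuration in $B_n$ is a forest $T$ all of whose components meet $\partial$. It induces a partition $\pi$ of $\partial$, and its completions are the spanning trees of $G_\xi/\pi$. Let $\mathcal V_\pi$ be the space of functions on $\partial$ that are constant on the blocks of $\pi$ and vanish at one fixed vertex, with block indicators as a basis. The matrix-tree theorem and the Schur complement formula give
$$\mathbf P_\xi(T)=Z_\xi^{-1}\det(\mathcal E_\xi|_{\mathcal V_\pi}),$$
where $Z_\xi$ does not depend on $T$. If $(f_i)$ is an $\mathcal E_0$-orthonormal basis of $\mathcal V_\pi$, then
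$$1\le\frac{\det(\mathcal E_\xi|_{\mathcal V_\pi})}{\det(\mathcal E_0|_{\mathcal V_\pi})}\le\exp\Big(\sum_i\big(\mathcal E_\xi(f_i)-\mathcal E_0(f_i)\big)\Big).\tag{3.1}$$
As both laws have total mass one, it remains to bound the sum in (3.1).

Let $u_i$ be the harmonic extension of $f_i$ to $G_0$. Fix $x_0$ in the annulus $\mathbb A=B_{3n}\setminus B_{2n-1}$, and set $v_i=u_i-u_i(x_0)$. Let $\chi$ equal $0$ on $B_{2n}$ and $1$ off $B_{3n-1}$, and be linear in $d_\infty(0,\cdot)$ in between. Then $u_i-\chi v_i$ extends $f_i$ and is constant on the outer boundary. Since $u_i$ is $\mathcal E$-orthogonal to $\chi v_i$ and $\chi^2v_i$,
$$\mathcal E_\xi(f_i)-\mathcal E_0(f_i)\le\mathcal E(\chi v_i)=\sum_{\{x,y\}}v_i(x)v_i(y)(\chi(x)-\chi(y))^2.\tag{3.2}$$

Let $u$ be a linear combination of the $u_i$ with unit energy. Its discrete derivatives are harmonic within distance $n/2$ of $\mathbb A$, so by the mean value inequality they are at most $C/n$ on $\mathbb A$. Hence $|u(x)-u(x_0)|\le C$ for $x\in\mathbb A$. Optimising over $u$ gives $\sum_iv_i(x)^2\le C$ on $\mathbb A$. The sum of (3.2) over $i$ is therefore at most $C\mathcal E(\chi)\le C$. $\square$

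## 4 Finding switches in the UST

We use the following known facts. The tree $\mathcal U$ is one-ended, and its planar dual $\mathcal U^*$ has the law of a translate of $\mathcal U$ [Pem, BLPS]. By [BCK2, Proposition 2.9], for large $\Lambda$ it holds with probability at least $1-Ce^{-c\Lambda^{1/16}}$ that
$$\Lambda^{-1}r^{8/5}\le|B_{\mathcal U}(x,r)|\le\Lambda r^{8/5},\qquad B_{\mathcal U}(x,r)\subseteq B_\infty(x,\Lambda r^{4/5})\tag{4.1}$$
for all $x\in B_\infty(0,n)$ and $1\vee e^{-\Lambda^{1/40}}n^\kappa\le r\le n^\kappa$. By [BM, Theorems 1.1 and 1.2] and [Law], for $r,t\ge1$,
$$\mathbf P\big(B_\infty(0,r)\not\subseteq B_{\mathcal U}(0,tr^\kappa)\big)\le Ct^{-1/5},\tag{4.2}$$
$$\mathbf P\big(|B_{\mathcal U}(0,r)|\le t^{-1}r^{8/5}\big)\le Ce^{-ct^{1/9}}.\tag{4.3}$$

### 4.1 Local moves

Fix $L\in\mathbb N$ and $\alpha>0$. Set $R=L^\kappa$, so that $R^{8/5}=L^2$. Partition $\mathbb Z^2$ into $L\times L$ *tiles*. The *interior* of a tile consists of the vertices whose four lattice neighbours are in the tile.

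Let $T$ be the set of tree edges in a tile. A *swap* replaces $T$ by $T'=T+e-f$, where:

- $e\notin T$ is a lattice edge in a bush that is contained in the interior of the tile;
- the cycle $C_e$ created by $e$ has length at most $R$ and $d_\infty$-diameter at least $\alpha L$;
- $f$ is another edge of $C_e$.

These conditions can be read off from $T$, and the reverse of a swap is a swap. Let $s(T)$ be the number of swaps available from $T$. Define a symmetric Markov kernel by setting
$$K(T,T')=\frac1{2\max\{s(T),s(T')\}}$$
for each swap, and giving the remaining mass, which is at least $1/2$, to $K(T,T)$.

A swap does not change which vertices are connected by $T$. In a finite box, $T$ and $T'$ therefore have the same completions to a spanning tree. Passing to the limit, we see that *applying $K$ independently in every tile preserves $\mathbf P$*.

Let $a>0$. Call a swap inside a bush $S$ *effective* for $S$ if it changes $W(S)$ by at least $aRL^4$. Call a piece *usable* if:

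- it lies in the interior of a tile;
- its length is in $[aR,R]$, and its side branches have depth at most $R$;
- at each of $z$ and $z'$ there is a side branch for which $K$ performs an effective swap with probability at least $a$.

The *block* of a tile is the $3\times3$ array of tiles centred on it. A tile is *good* if every path of $\mathcal U$ that starts in the tile and runs until it first leaves the block crosses a usable piece. This event depends only on edges within distance $3L$ of the centre of the tile.

**Proposition 4.1.** *For each $\epsilon>0$ there exist $\alpha,a>0$ and $L_0$ such that, for $L\ge L_0$, each tile is good with probability at least $1-\epsilon$.*

*Proof.* Let the tile contain $0$, and suppose that (4.1) holds with $n=10L$ for both $\mathcal U$ and $\mathcal U^*$. The numbers $a_0>a_1>\cdots$ below have the form $\Lambda^{-k}$, where each $k$ is an absolute constant chosen large in terms of the earlier ones. For large $\Lambda$, and then large $L$, all radii that we use are in the range of (4.1). Let $\gamma$ be a path as in the definition of a good tile.

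*Step 1: a segment with small side branches.* By (4.1), intrinsic balls of radius $a_0R$ have $d_\infty$-radius less than $L$, so $\gamma$ has length at least $a_0R$. We can thus centre $ca_0/a_1$ disjoint intrinsic balls of radius $3a_1R$ on the first half of $\gamma$. Their total volume is at least $c\Lambda^{-1}a_0a_1^{3/5}L^2$.

If all of them met the boundaries of tiles, then by (4.1) they would lie in a set of volume at most $C\Lambda a_1^{4/5}L^2$. This is impossible for small $a_1$. So one of them, say $B_{\mathcal U}(x_0,3a_1R)$, is in the interior of a tile.

Consider the $a_1R$ vertices of $\gamma$ that follow $x_0$. Each side branch there of depth at least $a_1R$ contains a ball of radius $a_1R/3$ lying in $B_{\mathcal U}(x_0,3a_1R)$. By (4.1) there are at most $C\Lambda^2$ such branches. Hence there is a segment of length $a_2R$ on which every side branch has depth less than $a_1R$. These branches are bushes in the interior of the tile.

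*Step 2: two deep bushes.* Each third of this segment carries a bush of depth at least $a_3R$. Otherwise the ball of radius $a_2R/7$ about its midpoint would be covered by $Ca_2/a_3$ balls of radius $2a_3R$. This would give $\Lambda^{-1}a_2^{8/5}\le C\Lambda a_2a_3^{3/5}$, which is false for small $a_3$.

Let $z,z'$ be the bases of such bushes in the first and last thirds. They determine a piece of length at least $a_2R/4$. It remains to find effective swaps for each of the two bushes. Let $S$ be either of them.

*Step 3: many cycles in $S$.* For some $w_0$ we have $B_{\mathcal U}(w_0,a_3R/3)\subseteq S$. By (4.2) and Markov's inequality, with probability at least $1-\Lambda^{-1}$, fewer than $\Lambda^{-1}(a_3/6)^{8/5}L^2$ vertices $w$ of the block fail to satisfy
$$B_\infty(w,a_4L)\subseteq B_{\mathcal U}(w,a_3R/6).$$
This event does not involve $\gamma$, and we assume that it holds. Then some $w\in B_{\mathcal U}(w_0,a_3R/6)$ satisfies the inclusion, and so $B_\infty(w,a_4L)\subseteq S$.

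Follow the path to infinity in $\mathcal U^*$ from a face $w^*$ adjacent to $w$. By (4.1), its edges numbered from $a_5R+1$ to $2a_5R$ cross lattice edges $e\notin\mathcal U$ in $B_\infty(w,a_4L)$. For each of these $a_5R$ edges, $C_e$ lies in $S$, and so has length at most $R$.

The cycle $C_e$ encloses the finite component of $\mathcal U^*$ cut off by the edge dual to $e$. This component contains $B_{\mathcal U^*}(w^*,a_5R)$. By (4.1), $C_e$ therefore has $d_\infty$-diameter at least $a_6L$, and hence length at least $a_7R$. We take $\alpha=a_6$.

*Step 4: many effective swaps on each cycle.* Write $C_e=(v_0,v_1,\dots,v_\ell=v_0)$, where $v_0$ is the vertex nearest to the base of $S$. For $0\le t<\ell$, let $S_t$ be the bush obtained by adding $e$ and deleting $\{v_t,v_{t+1}\}$. Thus $S=S_{t_0}$ for some $t_0$. Let $M_t$ be the total size of the components of $v_1,\dots,v_t$ after all edges of $C_e$ are deleted, with $M_0=0$.

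In $S_t$, the numbers $n_v$ for $v=v_1,\dots,v_{\ell-1}$ are the numbers $|M_t-M_i|$ with $0\le i<\ell$ and $i\ne t$. The other $n_v$ do not depend on $t$. Writing $\bar M$ for the average of the $M_i$, we obtain from (2.1) that
$$W(S_t)-W(S)=4\ell\,(M_t-M_{t_0})(M_t+M_{t_0}-2\bar M)+O(RL^2).\tag{4.4}$$

Whenever $t$ increases by $\ell/10$, the components added to $M_t$ contain an intrinsic ball of radius $\ell/30$, and so $M_t$ increases by at least $2a_8L^2$. Each bracket in (4.4) is therefore less than $a_8L^2$ in absolute value for at most $\ell/10+1$ values of $t$. For large $L$, at least $\ell/2$ values of $t$ thus change $W(S)$ by at least $a_9RL^4$. In total we have found at least $a_5a_7R^2/2$ such swaps.

*Step 5: each of these swaps has probability at least $a_{12}R^{-2}$.* Let $J$ be the set of edges $e'\notin\mathcal U$ in the tile for which $C_{e'}$ has $d_\infty$-diameter at least $\alpha L$. Then $s(T)\le R|J|$.

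Put $r=a_{10}R$. By (4.1), for each $e'\in J$ the finite dual component cut off by $e'$ contains a face at dual distance $2r$ from $e'$. Choose a maximal $r$-separated set among these faces. By comparing volumes, it has at most $C\Lambda a_{10}^{-8/5}$ elements. Each $e'\in J$ is crossed within the first $3r+1$ steps of the dual path to infinity from one of them. Hence $|J|\le R/a_{11}$.

After a swap $T'=T+e-f$, the cycle of an edge $e'\ne f$ changes only if it contained $f$. Such edges cross the path of $\mathcal U^*$ between the two faces adjacent to $f$. This path bounds the part of $S$ cut off by $f$, and so stays in the tile. Packing disjoint dual balls of radius $a_0R$ along it shows that its length is at most $R/a_{11}$. So $s(T)$ and $s(T')$ are at most $3R^2/a_{11}$, which proves the claim.

It follows that the piece is usable with $a=a_{13}$. The events that we assumed have probability tending to one as $\Lambda\to\infty$, and the proof is complete. $\square$

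### 4.2 Switches along a path

We now construct $\mathcal U$ in two stages. Let $\mathcal U_0$ be a UST. For each tile $\tau$, with $T$ the configuration of $\mathcal U_0$ there, draw three independent samples from $K(T,\cdot)$ and an independent uniform index $\omega_\tau\in\{1,2,3\}$. Form $\mathcal U$ by replacing $T$ with sample number $\omega_\tau$ in every tile. Then $\mathcal U$ has law $\mathbf P$.

Let $N(x,y)$ be the number of tiles met by $\gamma(x,y)$. A path does not enter a bush unless one of its ends lies there. So the paths from $x$ to $y$ in $\mathcal U_0$ and in $\mathcal U$ differ only within the tiles of $x$ and $y$, and $N(x,y)$ is the same for both trees. Note that
$$N(x,y)\le N(x,w)+N(w,y),\qquad d_\infty(x,y)\le LN(x,y),\qquad d_{\mathcal U}(x,y)\le L^2N(x,y).\tag{4.5}$$

Fix $x,y$. In each tile where their path in $\mathcal U_0$ crosses a usable piece, select one such piece by a fixed rule. Call it *active* if the first sample is $T$, the second is an effective swap at $z$, and the third is an effective swap at $z'$. Given $\mathcal U_0$, all the samples, and the indices of the other tiles, the active pieces are switches along $\gamma(x,y)$ with independent uniform states.

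**Proposition 4.2.** *The constants $\alpha,a,L_0$ can be fixed so that, for some $c,C\in(0,\infty)$ and all $L\ge L_0$, $x,y\in\mathbb Z^2$ and $n\ge1$,*
$$\mathbf P\big(N(x,y)=n,\text{ and there are fewer than }cn\text{ active pieces}\big)\le Ce^{-cn}.\tag{4.6}$$

*Proof.* We may assume $n\ge10$. There are at most $C^n$ connected sets of $n$ tiles that contain the tile of $x$. If half the tiles of such a set are not good for $\mathcal U_0$, then at least $cn$ of these are at mutual distance more than $30L$. By repeated use of Lemma 3.1, the probability that this happens for some such set is at most $(2C)^n(C\epsilon)^{cn}$. Choose $\epsilon$ in Proposition 4.1 so that this is at most $e^{-n}$.

Outside this event, if $N(x,y)=n$ then the path meets at least $n/2$ good tiles and leaves the block of each. It therefore crosses usable pieces in at least $n/18$ different tiles. Given $\mathcal U_0$, the selected pieces are active independently, each with probability at least $a^2/2$. A binomial tail bound gives (4.6). $\square$

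## 5 Correlator bounds

We first identify energies at which Proposition 2.3 applies.

**Lemma 5.1.** *(a) There exist $b,t_1>0$ such that, for every $L\ge L_0$, each active piece is a $b$-switch on the interval $\{\lambda:\ t_1/100<\lambda RL^2<t_1\}$.*

*(b) Let $L=L_0$. There is a finite set $\mathcal Z$ such that, for each interval $I$ with closure in $(0,2)\setminus\mathcal Z$, all active pieces are $b$-switches on $I$ for some $b=b(I)>0$.*

*Proof.* (a) Put $t=\lambda RL^2$, and allow $t$ to be complex with $|t|\le1/8$. A piece has $\mu$-mass at most $4L^2$, so the Green operator of each of its bushes has $\ell^\infty$ operator norm at most $4RL^2$. Thus $\lambda$ is not a Dirichlet eigenvalue, and (2.1) gives $|V_S(\lambda)|\le2|\lambda|\mu(S)$.

The absolute values of the off-diagonal entries of the factors (2.2) then sum to at most $2$. So $A,h,h'$ are analytic in $t$ and bounded by an absolute constant. A swap does not alter the linear term of (2.1). With absolute constants in the error terms, we therefore have
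$$A_{12}=\frac{d(z,z')}R+O(|t|),\qquad h=-\frac{\Delta W}{RL^4}\,t^2+O(|t|^3),$$
where $\Delta W$ is the change in $W$, and likewise for $h'$. Both leading coefficients are at least $a$ in absolute value. Take $t_1$ to be a small multiple of $a$. The derivative bounds follow from Cauchy's estimate.

(b) Up to translation, only finitely many switches fit in a tile of side $L_0$. For each possible active piece, $A_{12},h,h'$ are rational functions of $\lambda$, and by (a) none vanishes identically. Let $\mathcal Z$ consist of their zeros and the Dirichlet eigenvalues of the bushes involved. $\square$

Both regimes are covered by the following estimate.

**Proposition 5.2.** *Let $L\ge L_0$, and let $I\subseteq(0,(bRL^2)^{-1})$ be an open interval on which all active pieces are $b$-switches. There exist $c,C\in(0,\infty)$, depending only on $b$, such that*
$$\mathbf E\big(e^{cN(x,y)}Q(x,y;I)\big)\le CL^{-2}\qquad\text{for all }x,y\in\mathbb Z^2.$$

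*Proof.* Let $D$ be a finite union of tiles, and let $\Pi_\lambda(x,y)$ be the kernel of $\Pi_\lambda$ with respect to $\mu$. Set
$$m_x=\sum_{\lambda\in I}\Pi_\lambda(x,x),\qquad q(x,y)=\max_{\lambda\in I}|\Pi_\lambda(x,y)|,\qquad Q_D(x,y)=\sum_{\lambda\in I}|\Pi_\lambda(x,y)|.$$
By Cauchy–Schwarz, $q(x,y)\le Q_D(x,y)\le\sqrt{m_xm_y}$.

*Step 1: the diagonal.* A unit vector $\psi$ in the range of $\sum_{\lambda\in I}\Pi_\lambda$ has Dirichlet energy at most $(bRL^2)^{-1}$. Hence
$$|\psi(x)-\psi(x')|^2\le\frac{d_{\mathcal U}(x,x')}{bRL^2}.\tag{5.1}$$
Some $x'\in B_{\mathcal U}(x,R)$ has $\psi(x')^2\le|B_{\mathcal U}(x,R)|^{-1}$. Optimising over $\psi$ gives $m_x\le2|B_{\mathcal U}(x,R)|^{-1}+2/(bL^2)$. Writing $\|\cdot\|_p$ for the norm of $L^p(\mathbf P)$, we obtain from (4.3) that
$$\|m_x\|_p\le C_pL^{-2}\qquad\text{for all }p<\infty.\tag{5.2}$$

*Step 2: a single eigenvalue.* Let $\delta=e^{-c_1n}$, where $c_1$ is small. We claim that
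$$\mathbf P\big(N(x,y)=n,\ q(x,y)\ge\delta L^{-2}\big)\le Ce^{-cn}.\tag{5.3}$$
We may assume that $n$ is large. We may also assume that $\gamma(x,y)\subseteq D$, since otherwise $q(x,y)=0$. All active pieces then lie in $D$.

Put $r=\delta^4R$. By (5.2) and (4.3), outside an event of probability $C\delta$ we have $m_x,m_y\le\delta^{-1}L^{-2}$, and the balls $B_{\mathcal U}(x,r)$ and $B_{\mathcal U}(y,r)$ have volume at least $\delta r^{8/5}$. (The volume bound is automatic if $r<1$.)

The kernel $\Pi_\lambda(x,y)$ is the inner product of $\Pi_\lambda(x,\cdot)$ and $\Pi_\lambda(y,\cdot)$. These vectors have norm at most $\delta^{-1/2}/L$. By (5.1), they move by at most $C\delta^2/L$ when $x$ and $y$ move within the two balls. So the kernel varies by at most $C\delta^{3/2}L^{-2}$ over the product of the balls. Let $\varphi,\varphi'$ be the normalised indicators of the balls. If $q(x,y)\ge\delta L^{-2}$, then for some $\lambda\in I$,
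$$|\langle\varphi,\Pi_\lambda\varphi'\rangle|\ge\tfrac12\delta L^{-2}\cdot\delta r^{8/5}\ge\delta^9.$$

By Proposition 4.2, we may suppose that there are at least $cn$ active pieces. Condition on $\mathcal U_0$, the samples, the indices of tiles without an active piece, and the states of the first and last active pieces. Since $r<aR$, the two balls do not extend beyond these two pieces. Thus $\varphi$ and $\varphi'$ are now fixed, and Proposition 2.3 applies to the remaining switches. It bounds the conditional probability of the last display by $C\delta^{-36}e^{-cn}$. This proves (5.3) for small $c_1$.

By (5.2), (5.3) and Hölder's inequality, $\|q(x,y)\mathbf 1_{\{N(x,y)=n\}}\|_2\le CL^{-2}e^{-cn}$. Hence, for some $c_2>0$,
$$\big\|e^{3c_2N(x,y)}q(x,y)\big\|_2\le CL^{-2}.\tag{5.4}$$

*Step 3: summing over eigenvalues.* Since $\Pi_\lambda^2=\Pi_\lambda$,
$$Q_D(x,y)\le\sum_w\mu_w\min\big\{q(x,w)\sqrt{m_wm_y},\ q(y,w)\sqrt{m_wm_x}\big\}.$$
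Use the first expression when $N(x,w)\ge N(y,w)$, and the second otherwise. In the first case (4.5) gives
$$e^{c_2N(x,y)}\le e^{3c_2N(x,w)}e^{-c_2d_\infty(x,w)/L},$$
and the second case is symmetric. By (5.2) and (5.4),
$$\mathbf E\big(e^{c_2N(x,y)}Q_D(x,y)\big)\le CL^{-4}\sum_we^{-c_2d_\infty(0,w)/L}\le CL^{-2}.$$

As $D\uparrow\mathbb Z^2$, the Dirichlet spectral measures converge weakly to $\nu_{x,y}$, because they have total variation at most one and each moment is eventually constant. Since $I$ is open, $Q(x,y;I)\le\liminf Q_D(x,y)$. Fatou's lemma completes the proof. $\square$

*Proof of Theorem 1.1.* Take $L=L_0$, and apply Proposition 5.2 with Lemma 5.1(b), decreasing $b$ if necessary. Together with (4.5), this gives (1.1). By translation invariance, the same holds with $0$ replaced by any $x$.

The deduction of pure point spectrum is standard (cf. [AW]), but we shall need the argument again. Let $I'$ be $I$ with the atoms of $\nu_{x,x}$ removed, and set
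$$v_t(y)=\int_{I'}e^{it\lambda}\nu_{x,y}(d\lambda).$$
Then $\|v_t\|^2=\nu_{x,x}(I')$ for all $t$. By Cauchy–Schwarz, $\nu_{x,y}$ has no atoms in $I'$, so Wiener's theorem shows that the time average of $|v_t(y)|^2$ tends to zero. Since $|v_t|\le Q(x,\cdot\,;I)\in\ell^2(\mu)$, dominated convergence gives $\nu_{x,x}(I')=0$. Countably many intervals $I$ cover all but finitely many points of $[0,2]$, and so the spectrum is pure point.

There is no non-zero harmonic function in $\ell^2(\mu)$, so $0$ is not an eigenvalue. Since $\mathcal U$ is bipartite, neither is $2$. For $\lambda\in(0,2)\setminus\mathcal Z$, the eigenspace is spanned by the functions $y\mapsto\nu_{x,y}(\{\lambda\})$. These decay exponentially in $d_{\mathcal U}$ by (1.1), and the Gram–Schmidt procedure preserves this property.

For a fixed $\lambda\in\mathcal Z$, the eigenspace is a.s. spanned by finitely supported functions, by a known argument (see [LV]). Let $\Pi'$ project onto the part of the eigenspace orthogonal to all finitely supported eigenfunctions. Suppose $\psi$ is in the range of $\Pi'$ and vanishes on $B_{n+1}\setminus B_{n-1}$. Then $\psi\mathbf 1_{B_n}$ is a finitely supported element of the eigenspace, so it is orthogonal to $\psi$ and must vanish. Hence $\mathbf 1_{B_n}\Pi'\mathbf 1_{B_n}$ has rank, and therefore trace, at most $|B_{n+1}\setminus B_{n-1}|=o(|B_n|)$. By translation invariance its expected trace is proportional to $|B_n|$, and so $\Pi'=0$ a.s. $\square$

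*Proof of Corollary 1.2.* By [BCK2, Theorem 1.6(a)], $\mathbf P(d_{\mathcal U}(0,x)<t^{-1}d_\infty(0,x)^\kappa)\le Ce^{-ct^4}$ for $t\ge1$. The Borel–Cantelli lemma then shows that a.s. $d_{\mathcal U}(0,x)\ge c|x|^{5/4}(\log|x|)^{-1/4}$ for large $|x|$. With Theorem 1.1, this gives (a). The upper bound in (b) is immediate from (1.1).

For the lower bound, choose a spanning tree of $[-2n-1,2n+1]\times[-1,1]$ in which each $(k,0)$ with $|k|<2n$ is joined exactly to $(k\pm1,0)$. By Wilson's algorithm, $\mathcal U$ contains this tree with probability at least $e^{-Cn}$. On that event, the Chebyshev polynomial $T_n$ satisfies $T_n(1-\mathcal L)\mathbf 1_0=\frac12(\mathbf 1_x+\mathbf 1_{-x})$. Take a non-zero continuous function $0\le\chi\le1$ supported in $I$. Then
$$Q(0,x;I)\ge\int\chi(\lambda)T_n(1-\lambda)\,\nu_{x,0}(d\lambda)=\tfrac12\int\chi\,d\nu_{x,x}+\tfrac12\int\chi\,d\nu_{x,-x}.$$
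Approximate $\chi$ uniformly by polynomials. As $n\to\infty$, uniformly on the event, the first integral on the right tends to its positive value for the graph $\mathbb Z$, and the second tends to zero. $\square$

*Proof of Theorem 1.3.* For small $\lambda$, choose $L\ge L_0$ with $t_1/100\le\lambda L^{13/4}\le t_1/4$. Lemma 5.1(a), Proposition 5.2 and (4.5) give
$$\mathbf EQ(0,x;(\lambda,4\lambda))\le C\lambda^{8/13}\exp(-c\lambda^{4/13}|x|).\tag{5.5}$$
For any fixed $\beta$, the upper bound follows by covering $I_\lambda$ with such intervals.

For the lower bound, let $n=\lceil1/\lambda\rceil$ and $|x|\le\lambda^{-4/13}$. By [BCK2, Theorem 1.4],
$$c\lambda^{8/13}\le\mathbf E\tilde p_n(0,x)=\mathbf E\int(1-s)^n(1-s/2)\,\nu_{0,x}(ds).$$
Since $\mathcal U$ is bipartite, $|\nu_{0,x}|$ is symmetric about $1$, and so (5.5) also applies near $2$. Sum (5.5) over dyadic intervals near $0$ and near $2$. This shows that the energies outside $I_\lambda$ contribute at most
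$$C\lambda^{8/13}\big(\beta^{-8/13}+e^{-c\beta}+\lambda\big)+e^{-cn},$$
where the last term accounts for the middle of the spectrum. Taking $\beta$ large and then $\lambda_0$ small gives the result. $\square$

## 6 Scaling limits

*Proof of Theorem 1.5.* By the convergence established in [BCK1, HS], we can realise copies $\mathcal U_n$ of $\mathcal U$ on one probability space with $\mathcal T$, so that the following holds a.s. The spaces $(\mathcal U_n,n^{-\kappa}d_{\mathcal U_n})$ and $\mathcal T$ embed isometrically in a common space, in which the roots converge and $n^{-2}\mu^{\mathcal U_n}\to\mu_{\mathcal T}$ vaguely. Moreover, if vertices $x_n$ converge to $x$ in this space, then $n^{-1}x_n\to\phi_{\mathcal T}(x)$ in $\mathbb R^2$.

The local limit theorem of [CH], applied as in the proof of [BCK2, Theorem 1.7], gives
$$n^2\tilde p^{\,\mathcal U_n}_{k_n}(x_n,y_n)\to p_t^{\mathcal T}(x,y)\tag{6.1}$$
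whenever $x_n\to x$, $y_n\to y$ and $n^{-13/4}k_n\to t>0$. Write $p_t^{\mathcal T}(x,y)=\int e^{-ts}\nu_{x,y}^{\mathcal T}(ds)$ for the spectral representation of the limiting heat kernel, and set $Q^{\mathcal T}(x,y;I)=|\nu^{\mathcal T}_{x,y}|(I)$.

Fix $\lambda>0$ and let $I=(\lambda,4\lambda)$. Take even integers $k_n\sim n^{13/4}$ and vertices $x_n\to x$. Consider the images of the signed measures
$$n^2(1-s)^{k_n}(1-s/2)\,\nu^{\mathcal U_n}_{0,x_n}(ds)$$
under the map $s\mapsto(1-s)^{k_n}\in[0,1]$. By (6.1) their moments converge. By (6.1) and Cauchy–Schwarz, their total variations are bounded. They therefore converge weakly to the image of $e^{-s}\nu^{\mathcal T}_{\rho,x}(ds)$ under $s\mapsto e^{-s}$. Testing against continuous functions, and using the symmetry of $|\nu^{\mathcal U_n}_{0,x_n}|$ about $1$, we find that
$$Q^{\mathcal T}(\rho,x;I)\le2\liminf_{n\to\infty}n^2Q^{\mathcal U_n}(0,x_n;n^{-13/4}I).\tag{6.2}$$

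Next, $\mathbf EQ^2\le(\mathbf EQ)^{1/2}(\mathbf EQ^3)^{1/2}$, and the third moment is controlled by (5.2) and Fatou's lemma. So (5.5) yields, for large $n$,
$$\mathbf E\big(Q(0,x;n^{-13/4}I)^2\big)\le Cn^{-4}\lambda^{16/13}\exp(-2c\lambda^{4/13}|x|/n).$$
Combine this with (6.2). Fatou's lemma, applied first to the converging measures and then to $\mathbf P$, gives
$$\mathbf E\int_{\mathcal T}\exp\big(c\lambda^{4/13}|\phi_{\mathcal T}(x)|\big)Q^{\mathcal T}(\rho,x;I)^2\,\mu_{\mathcal T}(dx)\le C\lambda^{8/13}.\tag{6.3}$$
Apply this for all $\lambda\in2^{\mathbb Z}$. The argument with Wiener's theorem from Section 5 then shows that $\nu^{\mathcal T}_{\rho,\rho}$ is a.s. purely atomic.

By [BCK2, Proposition 8.2], for each $z\in\mathbb R^2$ the set $\phi_{\mathcal T}^{-1}(z)$ is a.s. a single point, and rerooting there, with $\phi_{\mathcal T}$ translated by $-z$, preserves the law of the tree. By [BCK1, Theorem 1.3], the image of $\mu_{\mathcal T}$ under $\phi_{\mathcal T}$ is a multiple of Lebesgue measure. So by Fubini's theorem, a.s., for $\mu_{\mathcal T}$-a.e. $y$ the measure $\nu^{\mathcal T}_{y,y}$ is purely atomic, and the integrals in (6.3) are finite with $y$ in place of $\rho$.

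The functions $p_1^{\mathcal T}(y,\cdot)$ for such $y$ span a dense subspace of $L^2(\mu_{\mathcal T})$, because $e^{-\mathcal L_{\mathcal T}}$ is injective. Hence the spectrum is pure point. The eigenspace of $\lambda_j$ is spanned by the functions $x\mapsto\nu^{\mathcal T}_{y,x}(\{\lambda_j\})$, and these have the stated integrability after $c$ is decreased. Orthonormalising a countable spanning family of them completes the proof. $\square$

## 7 Higher dimensions

For $d\ge3$, we replace Sections 3 and 4 by a pattern theorem in the spirit of Kesten's theorem for self-avoiding walks [Kes].

*Proof of Theorem 1.6.* Let $\mathcal U$ now be the uniform spanning forest, that is, the limit of the USTs of wired boxes. Let tiles be cubes of side $L=100$, and take $R=1$. Define swaps, the kernel $K$ and the two-stage construction as in Section 4, but with no restriction on the size of the cycle.

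Translate the following ten-vertex pattern $\Gamma$ to the middle of each tile. Take $z=0$ and $z'=e_1$, together with the two unit squares
$$\{e_2,\ 2e_2,\ 2e_2-e_1,\ e_2-e_1\},\qquad\{e_1+e_2,\ e_1+2e_2,\ 2e_1+2e_2,\ 2e_1+e_2\}.$$
Say that the pattern *occurs* if $(-e_1,z,z',2e_1)$ is a piece whose only side branches are these two squares, hanging from $z$ and $z'$ as paths in the orders listed. A swap in either square can change $W$ from $84$ to $60$. Each occurrence in $\mathcal U_0$ therefore becomes an active piece with a fixed positive probability, and has $A_{12}=1$ and $h,h'\not\equiv0$. So Lemma 5.1(b) holds.

It suffices to prove (4.6). Given this, the proof of Proposition 5.2 applies with the bound $m_x\le1$ in place of (5.2), and with normalised point masses as $\varphi,\varphi'$. All kernels vanish between different components, and the proof of Theorem 1.1 is unchanged.

For $v\in\mathbb Z^d$, let $F(v)$ be the set of points of $v+[-3L,3L]^d$ at which at most one coordinate is extremal. It contains the copy of $\Gamma$ in the tile of $v$. The graph $F(v)\setminus\Gamma$ is $2$-connected, since it is covered by unit squares that are linked to one another through common edges. By Menger's theorem, any two of its vertices can be joined to the entry and exit vertices of $\Gamma$ by disjoint paths. Adding edges of $F(v)\setminus\Gamma$, we obtain a spanning tree of $F(v)$ in which the pattern occurs and is crossed by the path between those two vertices.

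Fix $x,y,n$ and a coset of $7L\mathbb Z^d$. Consider the sets $F(v)$, with $v$ in the coset and within distance $nL$ of $x$, that contain neither $x$ nor $y$. Work with the UST of a much larger wired box, with each edge oriented towards $y$. Let $F_1,F_2,\dots$ be the sets met by $\gamma(x,y)$, in order of first entry. Call $F_i$ a *success* if the pattern occurs in it and is crossed during the first visit.

Condition on the path up to the vertex $p^-$ just before it enters $F_i$, on the identity of $F_i$, and on which earlier sets were successes. Let $q^+$ be the vertex just after the last visit to $F_i$. We claim that $p^-$ and $q^+$ have distinct neighbours $p,q\in F_i$. This is clear unless the path meets $F_i$ in a single vertex. That vertex has only one neighbour outside the full cube, so one of $p^-,q^+$ lies in the cube and has two extremal coordinates. It therefore has a second neighbour in $F_i$.

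Now redirect $p^-$ to $p$ and $q$ to $q^+$. Direct the rest of $F_i$ towards $q$ along a spanning tree in which the path from $p$ to $q$ crosses the pattern. The old path from $q^+$ to $y$ avoids $F_i\cup\{p^-\}$, so the result is again a spanning tree. It has the same conditioned data, and $F_i$ is a success. Only the outgoing edges of $F_i\cup\{p^-\}$ have changed, so the map is at most $(2d)^{|F_i|+1}$-to-one. The conditional probability of success is thus at least $(2d)^{-|F_i|-1}$.

If $N(x,y)=n$, then for some coset the path meets at least $n(7L)^{-d}-2$ of the sets considered. Comparison with a binomial variable shows that the probability that $N(x,y)=n$ and fewer than $cn$ patterns are crossed is at most $Ce^{-cn}$. This event depends on finitely many edges, so the bound passes to the infinite-volume limit. Applying it to $\mathcal U_0$, and using a second binomial bound for the samples, gives (4.6). $\square$
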